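\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}

\title{Small division rings are commutative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a division ring with only countably many $1$-types over each finite subset is commutative. In particular, every infinite small division ring is an algebraically closed field. This answers questions of Wagner and Milliet and proves Vaught's conjecture for division rings, and more generally for rings without zero divisors. The same argument shows that the stable fields conjecture implies that all stable division rings are commutative. Combined with a theorem of Johnson and Ye, it shows that strongly stable division rings are commutative.
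\end{abstract}

\maketitle

\section{Introduction}

A structure is \emph{small} if its theory has only countably many complete $n$-types over $\emptyset$ for each $n$. It is \emph{weakly small} if there are only countably many complete $1$-types over each of its finite subsets. Small structures and minimal structures are weakly small. Every countable complete theory with fewer than $2^{\aleph_0}$ countable models is small.

\subsection*{Previous results}
Wagner \cite{W} proved that an infinite small field is algebraically closed, and asked whether a small division ring must be commutative. Milliet \cite{M1} proved this in positive characteristic. He left two cases open:
\begin{itemize}
\item Is a small division ring of characteristic zero commutative? \cite[Question 1]{M1}
\item Is a weakly small division ring commutative? \cite[Question 4]{M1}
\end{itemize}
In \cite{M2} he showed that a weakly small division ring of positive characteristic is locally finite-dimensional over its centre, and is commutative if the characteristic is $2$. He also recorded Vaught's conjecture for division rings of positive characteristic. To our knowledge these are the best previous results on the two questions.

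In characteristic zero, results of this kind are known when a good rank is available. Superstable \cite{CS} and supersimple \cite{PSW} division rings are commutative, and Hempel and Palac\'in \cite{HP} proved that superrosy division rings are finite-dimensional over their centres. These proofs use the Lascar inequalities, which smallness does not provide.

\subsection*{New results}
We answer both questions.

\begin{thmx}\label{A}
Every weakly small division ring is commutative. In particular, every infinite small division ring is an algebraically closed field.
\end{thmx}

By a \emph{domain} we mean a nonzero associative ring without zero divisors, not necessarily commutative.

\begin{corx}\label{B}
Every weakly small domain is a field. The complete theory of an infinite domain, in the language of rings, has $\aleph_0$ countable models if the domain is an algebraically closed field, and $2^{\aleph_0}$ countable models otherwise. Thus Vaught's conjecture holds for domains.
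\end{corx}

The method also applies to stable division rings. The \emph{stable fields conjecture} says that every infinite stable field is separably closed. In positive characteristic, Milliet \cite{M3} proved that stable division rings are finite-dimensional over their centres, and Conant, Freitag, Terry and Ye \cite{CFTY} recently proved the conjecture. So stable division rings of positive characteristic are commutative. In characteristic zero, as far as we know, commutativity was not known to follow from the conjecture.

\begin{thmx}\label{C}
The centre of a noncommutative stable division ring $D$ contains an infinite definable subfield that is not separably closed. If $D$ is infinite-dimensional over its centre, then $D$ has characteristic zero, and the subfield can be chosen so that it does not contain all roots of unity.
\end{thmx}

\begin{corx}\label{D}
\textup{(1)} The stable fields conjecture implies that every stable division ring is commutative.

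\textup{(2)} Every strongly stable division ring is commutative.
\end{corx}

Here \emph{strongly stable} means stable and strongly dependent. Part (2) uses the recent theorem of Johnson and Ye \cite{JY} on strongly stable fields, and extends the superstable case. We do not prove unconditionally that all stable division rings are commutative.

\subsection*{The method}
We start from the key idea of Hempel and Palac\'in (Steps 3, 7, 8 and 11 in the proof of the main theorem of \cite{HP}). They solve $ax-xa=1$, regard the centre of the centralizer of $x$ as a differential field, and interpret conjugation as a logarithmic derivative. Rank inequalities then show that certain homomorphisms are surjective. This produces two anticommuting elements, which is impossible.

We use the same configuration, but do not prove that these homomorphisms are surjective. Instead, the logarithmic derivative gives a definable group of automorphisms $h\mapsto h+s$ of a field containing $h=xa$. From it we obtain a definable \emph{ring} $R$ and a definable multiplicative group $H$ with
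\[
1+Rh^{-1}\subseteq H\qquad\text{and}\qquad -1\notin H.
\]
A chain condition makes $R$ a field. If $R$ is algebraically closed, then $H$ contains every rational function in $\Q(h)$ with value $1$ at infinity. This is incompatible with both weak smallness and stability.

Several ingredients have precedents. Passing from an additive subgroup to its ring of multipliers is a standard device for fields of finite Morley rank \cite{P}. The map $y\mapsto\sigma(y)/y$ is familiar from the study of superstable fields with automorphisms \cite{H}. In \cite{CFTY}, the order property is obtained from a multiplicative subgroup modulo which a power of Frobenius acts trivially.

\section{Conventions and quoted results}

Fields are commutative and subrings contain $1$. Weak smallness and stability pass to reducts, so we work in the language of rings. Definable means definable with parameters.

For a division ring $D$, we write $Z(D)$ for its centre and $C(B)$ for the centralizer of $B\subseteq D$. We call $D$ \emph{centrally finite} if it is finite-dimensional over $Z(D)$. If $B$ is a finite set of pairwise commuting elements, then $Z(C(B))$ is a $B$-definable field containing $B$ and $Z(D)$. For finite $A\subseteq D$ we put $D_A=\dcl(A)$, which is a division subring of $D$.

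\begin{fact}[Wagner \cite{W}; see also {\cite[Section 2]{M2}}]\label{wagner}
\leavevmode
\begin{enumerate}
\item An infinite small field is algebraically closed.
\item An infinite weakly small field contains all roots of unity, and its multiplicative group is divisible.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[\S\S13, 15]{L}}]\label{alg}
Let $D$ be a division ring.
\begin{enumerate}
\item \textup{(Wedderburn, Jacobson)} If $D$ is algebraic over a finite prime field, then $D$ is commutative.
\item If $D$ has finite left dimension over a subfield, then $D$ is centrally finite.
\item \textup{(Brauer)} If $u\in D$ is algebraic over $Z(D)$, then $D$ has finite left dimension over $C(u)$.
\end{enumerate}
\end{fact}

\begin{fact}[see \cite{GS}]\label{brauer}
The Brauer group $\Br(K)$ of a field $K$ is a torsion group.
\begin{enumerate}
\item If $K$ is separably closed, then $\Br(K)=0$.
\item If $K$ is perfect of characteristic $p>0$, then $\Br(K)$ has no element of order $p$.
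\item \textup{(Merkurjev--Suslin \cite{MS})} If $q$ is a prime and $K$ contains a primitive $q$th root of unity, then the $q$-torsion of $\Br(K)$ is generated by the symbol algebras $(b,c)_q$ with $b,c\in K^\times$. Such an algebra splits if $b$ is a $q$th power.
\end{enumerate}
\end{fact}

\begin{fact}[Baldwin--Saxl; see {\cite[Proposition 1.4]{P}}]\label{bs}
For every uniformly definable family of subgroups of a stable group, there is a finite bound on the length of strict chains of intersections of members of the family.
\end{fact}

\section{A chain condition and the equation $ax-xa=1$}

The following local chain condition is known (see \cite[Section 1]{M2}). We include the short proof.

\begin{lemma}\label{dcc}
Let $M$ be a weakly small ring and $A\subseteq M$ a finite set. If $G_0\supseteq G_1\supseteq\cdots$ are $A$-definable additive subgroups of $M$, then the sequence $G_n\cap\dcl(A)$ is eventually constant.
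\end{lemma}

\begin{proof}
Otherwise, after passing to a subsequence, we can choose $g_n\in\dcl(A)$ with $g_n\in G_n\setminus G_{n+1}$. For each $\varepsilon\in\{0,1\}^{\N}$, the cosets
\[
\sum_{i<n}\varepsilon_i g_i+G_n\qquad(n\in\N)
\]
are nonempty, nested and $A$-definable, so they form a partial type over $A$. If two sequences first differ at $n$, their cosets of $G_{n+1}$ are disjoint. This gives $2^{\aleph_0}$ complete $1$-types over $A$, a contradiction.
\end{proof}

Consider the following condition on a division ring $D$.
\begin{itemize}
\item[$(*)$] For every finite $A\subseteq D$, every $A$-definable additive subgroup $V$ of $D$, and all $\lambda_0,\lambda_1,\ldots\in D_A^\times$, the sequence
\[
D_A\cap\lambda_0V\cap\dots\cap\lambda_nV\qquad(n\in\N)
\]
is eventually constant.
\end{itemize}
Weakly small division rings satisfy $(*)$ by Lemma \ref{dcc}. Stable division rings satisfy it by Fact \ref{bs}.

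\begin{lemma}\label{subring}
If $D$ satisfies $(*)$, then every definable subring $R$ of $D$ is a division ring.
\end{lemma}

\begin{proof}
Let $0\neq r\in R$, and choose a finite set $A$ containing $r$ over which $R$ is defined. Apply $(*)$ with $V=R$ and $\lambda_i=r^i$. For large $n$ we get
\[
r^n\in D_A\cap r^nR=D_A\cap r^{n+1}R.
\]
Hence $r^{-1}\in R$.
\end{proof}

Milliet proved versions of the next lemma for small division rings \cite[Section 3]{M2} and for stable division rings \cite{M4}. The proof below needs only $(*)$.

\begin{lemma}\label{weyl}
Suppose $D$ satisfies $(*)$. Let $A\subseteq D$ be finite, and let $x\in A$ be transcendental over $Z(D_A)$. Then $ax-xa=1$ for some $a\in D$. If moreover $C(x^n)=C(x)$ for all $n\geq1$, then $D$ has characteristic zero.
\end{lemma}

\begin{proof}
Put $\Delta=D_A$ and $V=\{xu-ux:u\in D\}$. The polynomial ring $\Delta[t]$ in a central variable $t$ acts on $\Delta$ from the left by
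\[
\Big(\sum_j c_jt^j\Big)\cdot u=\sum_j c_j\,u\,x^j .
\]
This action is faithful. Indeed, suppose its annihilator, a two-sided ideal, is nonzero, and let $f$ be a monic element of least degree in it. For $c\in\Delta$, the polynomial $cf-fc$ lies in the annihilator and has smaller degree, so it is zero. Thus $f\in Z(\Delta)[t]$. But $f(x)=f\cdot1=0$, contrary to the transcendence of $x$.

Let $\lambda_0,\dots,\lambda_n\in\Delta^\times$. The ring $\Delta[t]$ is a principal right ideal domain, hence a right Ore domain. So there is a nonzero
\[
g\in\bigcap_{i\le n}\lambda_i(x-t)\Delta[t].
\]
Since $(x-t)\cdot u=xu-ux$, faithfulness gives
\[
0\neq g\cdot\Delta\subseteq\Delta\cap\lambda_0V\cap\dots\cap\lambda_nV .
\]
By $(*)$, the group $I=\Delta\cap\bigcap_{\lambda\in\Delta^\times}\lambda V$ equals one of these finite intersections, so $I\ne0$. As $I$ is a left ideal of $\Delta$, we have $I=\Delta$. In particular $-1\in V$, which gives $a$.

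By induction, $ax^n-x^na=nx^{n-1}$. In characteristic $p>0$ this would give $a\in C(x^p)\setminus C(x)$. The last assertion follows.
\end{proof}

\section{The main construction}

The next proposition makes no model-theoretic assumption on $D$.

\begin{prop}\label{main}
Let $D$ be a division ring of characteristic zero with centre $Z$. Suppose that $a,x\in D$ satisfy
\[
ax-xa=1\qquad\text{and}\qquad C(x^2)=C(x).
\]
Put $h=xa$ and $F=Z(C(h))$. Then there are a subring $R$ of $Z$ and a subgroup $H$ of $F^\times$, both definable over $\{a,x\}$, such that
\[
1+rh^{-1}\in H\quad\text{for all }r\in R,\qquad\text{and}\qquad -1\notin H.
\]
\end{prop}

\begin{proof}
Note that $a$, $x$ and $h$ are nonzero, and that $F$ is a field containing $Z$ and $h$.

\medskip\noindent\emph{Step 1: the logarithmic derivative.}
Let $\delta(u)=au-ua$. This is a derivation of $D$ with $\delta(x)=1$. If $u\in C(x)$, applying $\delta$ to $ux=xu$ gives
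\[
\delta(u)x+u=u+x\delta(u).
\]
So $\delta$ maps $C(x)$ into itself. Put $E=Z(C(x))$. If $y\in E$ and $u\in C(x)$, then $y$ commutes with $\delta(u)$, so applying $\delta$ to $yu=uy$ gives $\delta(y)u=u\delta(y)$. Thus $\delta$ restricts to a derivation of the field $E$.

For $y\in E$ we have $hy-yh=x\delta(y)$, because $y$ commutes with $x$. Hence for $y\in E^\times$,
\[
\ell(y):=y^{-1}hy-h=x\,\frac{\delta(y)}{y}\in E .
\]
By the Leibniz rule, $\ell$ is a homomorphism from $E^\times$ to $(E,+)$. Its image $L$ is an additive group containing $\ell(x)=1$. Put
\[
S=\{s\in Z: sL\subseteq L\}.
\]
This is a subring of $Z$, definable over $\{a,x\}$. Since $1\in L$, we have $S\subseteq L$. Therefore $h$ is conjugate to $h+s$ for every $s\in S$.

\medskip\noindent\emph{Step 2: an action of $(S,+)$ on $F$.}
For $s\in S$, choose $g\in D^\times$ with $g^{-1}hg=h+s$. The automorphism $u\mapsto g^{-1}ug$ of $D$ maps $C(h)$ onto $C(h+s)$, and $C(h+s)=C(h)$ because $s$ is central. So it restricts to an automorphism $\sigma_s$ of $F$, with $\sigma_s(h)=h+s$.

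Any other choice of $g$ has the form $cg$ with $c\in C(h)$, and $c$ commutes with every element of $F$. So $\sigma_s$ depends only on $s$. For $s\in S$ and $y,w\in F$ we thus have
\[
w=\sigma_s(y)\iff \exists g\,\big(g\neq0\ \wedge\ hg=g(h+s)\ \wedge\ yg=gw\big),
\]
so the map $(s,y)\mapsto\sigma_s(y)$ is definable over $\{a,x\}$.

If $g$ and $g'$ are chosen for $s$ and $s'$, then $(gg')^{-1}h(gg')=h+s+s'$. Hence $s\mapsto\sigma_s$ is an action of $(S,+)$ on $F$. Since $\ell(x)=1$, we have $\sigma_1(y)=x^{-1}yx$.

\medskip\noindent\emph{Step 3: the ring $R$.}
For $s\in S$ let
\[
H_s=\{\sigma_s(y)/y: y\in F^\times\}.
\]
As $F$ is commutative, $H_s$ is a subgroup of $F^\times$. For $s,s'\in S$ and $y\in F^\times$, setting $w=\sigma_{-s'}(y)$ gives
\[
\frac{\sigma_{s-s'}(y)}{y}=\frac{\sigma_s(w)}{w}\cdot\Big(\frac{\sigma_{s'}(w)}{w}\Big)^{-1}.
\]
Hence
\begin{equation}\label{diff}
H_{s-s'}\subseteq H_sH_{s'}.
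\end{equation}
Define
\[
R=\{r\in S: H_{rs}\subseteq H_s\text{ for all }s\in S\}
\qquad\text{and}\qquad H=H_1.
\]
Both sets are definable over $\{a,x\}$, and $1\in R$. Let $r,r'\in R$ and $s\in S$. By \eqref{diff} and the definition of $R$,
\[
H_{(r-r')s}\subseteq H_{rs}H_{r's}\subseteq H_s
\qquad\text{and}\qquad
H_{rr's}\subseteq H_{r's}\subseteq H_s .
\]
So $R$ is a subring of $Z$. For $r\in R$ we have
\[
1+rh^{-1}=\sigma_r(h)/h\in H_r\subseteq H_1=H.
\]

\medskip\noindent\emph{Step 4: $-1\notin H$.}
Otherwise $x^{-1}yx=-y$ for some $y\in F^\times$. Then $y$ commutes with $x^2$ but not with $x$, contrary to the hypothesis.
\end{proof}

\begin{prop}\label{wild}
Let $D$, $R$ and $H$ be as in Proposition \ref{main}, and suppose that $R$ is a field.
\begin{enumerate}
\item If $R$ is algebraically closed, then $D$ has $2^{\aleph_0}$ complete $1$-types over $\{a,x\}$.
\item If $R$ contains all roots of unity, then $D$ is unstable.
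\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $P\in\Q[T]$ splits over $R$ and $P(0)=1$. Then $P=\prod_i(1+r_iT)$ for some $r_i\in R$. Since $H$ is a group,
\begin{equation}\label{split}
P(h^{-1})\in H.
\end{equation}

(1) For $\varepsilon\in\{1,-1\}^{\N}$ and $n\in\N$, put $b_{\varepsilon,n}=\sum_{i<n}\varepsilon_ih^{-i}$. Consider the following set of formulas over $\{a,x\}$:
\[
p_\varepsilon(y)=\big\{\,\varepsilon_nh^n(y-b_{\varepsilon,n})\in H\ :\ n\in\N\,\big\}.
\]
For $n<N$ we have
\[
\varepsilon_nh^n(b_{\varepsilon,N}-b_{\varepsilon,n})
=1+\sum_{n<i<N}\varepsilon_n\varepsilon_i\,h^{-(i-n)},
\]
which lies in $H$ by \eqref{split}. Thus $b_{\varepsilon,N}$ satisfies the first $N$ formulas of $p_\varepsilon$, and so $p_\varepsilon$ is consistent.

If $\varepsilon$ and $\varepsilon'$ first differ at $n$, then $b_{\varepsilon,n}=b_{\varepsilon',n}$. So $p_\varepsilon\cup p_{\varepsilon'}$ requires both $h^n(y-b_{\varepsilon,n})$ and its negative to lie in $H$. This is impossible because $-1\notin H$. The sets $p_\varepsilon$ therefore extend to $2^{\aleph_0}$ distinct complete types.

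(2) For every $d\geq1$ the polynomial $1-T^d$ splits over $R$. So $1-h^{-d}\in H$ by \eqref{split}.

There is an $m\geq1$ such that $-h^{md}\notin H$ for all $d\geq1$. Indeed, if $hH$ has finite order in $F^\times/H$, let $m$ be this order and use $-1\notin H$. Otherwise take $m=1$, since $-h^d\in H$ would imply $h^{2d}\in H$.

Let $u_i=h^{mi}$ for $i\in\N$, and let $\varphi(u,v)$ be the formula $1-vu^{-1}\in H$. If $i>j$, then $1-u_ju_i^{-1}=1-h^{-m(i-j)}\in H$. If $i=j$, then $1-u_ju_i^{-1}=0\notin H$. If $j=i+d$ with $d\geq1$, then
\[
1-u_ju_i^{-1}=-h^{md}\,(1-h^{-md})\notin H .
\]
So $\varphi(u_i,u_j)$ holds exactly when $i>j$, and $\varphi$ has the order property.
\end{proof}

\section{Weakly small division rings}

It is not known whether infinite weakly small fields are algebraically closed. The next two lemmas avoid this problem.

\begin{lemma}\label{cf}
A weakly small, centrally finite division ring $D$ is commutative.
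\end{lemma}

\begin{proof}
If $Z=Z(D)$ is finite, apply Fact \ref{alg}(1). Otherwise $Z$ is an infinite field, and it is weakly small because it is a $\emptyset$-definable subset of $D$. By Fact \ref{wagner}(2), $Z$ contains all roots of unity and $Z^\times$ is divisible. In particular $Z$ is perfect. By Fact \ref{brauer}(2) and (3), the torsion group $\Br(Z)$ has no element of prime order. So $\Br(Z)=0$ and $D=Z$.
\end{proof}

\begin{lemma}\label{acf}
Let $D$ be a weakly small division ring that is not centrally finite. Then every infinite definable subfield $K$ of $D$ is algebraically closed. Consequently, $K$ contains every element of $D$ that centralizes $K$ and is algebraic over $K$.
\end{lemma}

\begin{proof}
Fix $n\geq1$. By Fact \ref{alg}(2), there are $e_1,\dots,e_n\in D$ that are left linearly independent over $K$. The map
\[
f\colon K^n\to D,\qquad (c_1,\dots,c_n)\mapsto\sum_i c_ie_i
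\]
is injective, and both $K$ and $f$ are definable over some finite set $A$.

Let $q$ be a complete $n$-type over $\emptyset$ in the theory of the field $K$. The sets $f(\psi(K))$, for $\psi\in q$, are $A$-definable subsets of $D$ with the finite intersection property. So they extend to a complete $1$-type over $A$. Since $f$ is injective, distinct types $q$ give distinct $1$-types. Hence there are only countably many $q$.

As $n$ was arbitrary, $K$ is small. It is algebraically closed by Fact \ref{wagner}(1). For the last assertion, such an element generates a finite field extension of $K$, so it lies in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose $D$ is weakly small and noncommutative. By Lemma \ref{cf} it is not centrally finite, so Lemma \ref{acf} applies.

There is a noncentral element $x$ that lies in no finite subfield of $D$. In characteristic zero any noncentral element will do. In characteristic $p$, suppose all noncentral elements were algebraic over $\mathbb F_p$, and fix a noncentral $u$. Every central $z=(u+z)-u$ would be a difference of two commuting algebraic elements, hence algebraic. This contradicts Fact \ref{alg}(1).

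Choose $b$ with $bx\neq xb$, and put $A=\{x,b\}$.

\medskip\noindent\emph{Claim 1: $x$ is transcendental over $Z(D_A)$.}
Otherwise, let $B\subseteq Z(D_A)$ be the set of coefficients of a nonzero polynomial vanishing at $x$. Then $K=Z(C(B))$ is a definable field containing $B$. Both $x$ and $b$ lie in $C(B)$, so both centralize $K$. Thus $K(x)$ is a finite field extension of $K$. By the choice of $x$, the field $K$ is infinite. Lemma \ref{acf} now gives $x\in K$, so $x$ commutes with $b$, a contradiction.

\medskip\noindent\emph{Claim 2: $C(x^n)=C(x)$ for all $n\geq1$.}
Let $K=Z(C(x^n))$. The element $x$ centralizes $K$, and $x^n\in K$. As in Claim 1, $K$ is infinite and $x\in K$. Hence $C(x^n)\subseteq C(x)$. The reverse inclusion is clear.

\medskip
By the two claims and Lemma \ref{weyl}, $D$ has characteristic zero and $ax-xa=1$ for some $a\in D$. Let $R$ be the definable subring of $Z(D)$ given by Proposition \ref{main}. It is a field by Lemma \ref{subring}. It is infinite, so it is algebraically closed by Lemma \ref{acf}. By Proposition \ref{wild}(1), there are $2^{\aleph_0}$ complete $1$-types over $\{a,x\}$. This contradicts weak smallness.

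The statement about small division rings now follows from Fact \ref{wagner}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Let $M$ be a weakly small domain, and let $r,c\in M$ with $r\neq0$. Apply Lemma \ref{dcc} to the groups $r^nM$, $n\ge1$, over $\{r,c\}$. For large $n$ we get $r^nc\in r^{n+1}M$, and cancelling $r^n$ gives $c\in rM$. Thus $rM=M$, and symmetrically $Mr=M$. So $M$ is a division ring, and it is a field by Theorem \ref{A}.

Now let $T$ be the complete theory of an infinite domain. If $T$ is small, then by the above and Fact \ref{wagner}(1) it is the theory of algebraically closed fields of some characteristic. Such a theory has exactly $\aleph_0$ countable models, classified by transcendence degree.

If $T$ is not small, some type space $S_n(T)$ is an uncountable compact metrizable space, and so has cardinality $2^{\aleph_0}$. Every type is realized in a countable model, and each countable model realizes only countably many types. Hence $T$ has $2^{\aleph_0}$ countable models.
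\end{proof}

\section{Stable division rings}

\begin{proof}[Proof of Theorem \ref{C}]
Let $D$ be stable and noncommutative, with centre $Z$. If $D$ is centrally finite, then $Z$ is infinite by Fact \ref{alg}(1) and is not separably closed by Fact \ref{brauer}(1). So assume $D$ is not centrally finite. By Fact \ref{bs}, centralizers in $D$ satisfy both the ascending and the descending chain condition.

We first show that some element of $D$ is transcendental over $Z$. Suppose not. Among the centralizers of finite sets over which $D$ has finite left dimension, choose a minimal one, $C_0$. (The family contains $D=C(\emptyset)$.) Every $u\in C_0$ is algebraic over $Z\subseteq Z(C_0)$. By Fact \ref{alg}(3), $C_0$ has finite left dimension over $C_0\cap C(u)$, and hence so does $D$. Minimality gives $C_0\subseteq C(u)$. Thus $C_0$ is commutative, contrary to Fact \ref{alg}(2).

Let $x_0$ be transcendental over $Z$. The ascending chain $C(x_0^{n!})$ is constant from some index $N$ on. Put $x=x_0^{N!}$. Then $x$ is transcendental over $Z$, and $C(x^n)=C(x)$ for all $n\geq1$.

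By the descending chain condition there is a finite set $A$ containing $x$ with $C(A)=Z$. Then $Z(D_A)\subseteq Z$, so $x$ is transcendental over $Z(D_A)$. By Lemma \ref{weyl}, $D$ has characteristic zero and $ax-xa=1$ for some $a\in D$.

Let $R\subseteq Z$ be the definable subring given by Proposition \ref{main}. By Lemma \ref{subring} it is a field, and it is infinite. Since $D$ is stable, Proposition \ref{wild}(2) shows that $R$ does not contain all roots of unity. In particular $R$ is not separably closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
A field definable in a stable structure is stable, so (1) follows from Theorem \ref{C}. Johnson and Ye \cite{JY} proved that every infinite field definable in a strongly stable structure is algebraically closed. Together with Theorem \ref{C}, this gives (2).
\end{proof}

\end{document}
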